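\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Question}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ff}{\mathrm{F}_4}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Frob}{\mathrm{Frob}}
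\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\rr}{\mathrm{r}_0}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title{Level one cuspidal representations of $\GL_{26}$ over $\Q$\\ of type $\Ff$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\GL_{26}$ over $\Q$ has infinitely many algebraic, cuspidal, level one automorphic representations of type $\Ff$: their Satake parameters are the Frobenius classes of a conductor one Galois representation with Zariski dense image in $\Ff$. Such representations were predicted by Shan on the basis of the conjectures of Arthur and Langlands. We obtain them for an explicit set of weights of positive density.

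First, we show that ordinary families through $\Sym^{16}\Delta\oplus\Sym^{8}\Delta$ occur in the completed cohomology of a Shimura variety for $\mathrm{U}(25,1)$. For this we place them in a larger family, in which the reducible locus has codimension at least nine.

Then, since representations of type $\Ff$ are never cohomological, we prove a classicality theorem in an irregular weight, using the Sen operator and a translation functor.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Cuspidal representations with exceptional image}

The conjectures of Fontaine--Mazur and Langlands match irreducible geometric Galois representations with algebraic cuspidal representations of general linear groups. On the Galois side, every exceptional group is known to occur as the Zariski closure of an image \cite{DR,Yun,Pat,BCE}. Much less is known when one asks for automorphy over $\Q$, or fixes the conductor.

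Let $\rr:\Ff\to\mathrm{SO}_{26}$ be the smallest nontrivial representation of $\Ff$. For positive integers $a,b,c,d$, let $\HT(a,b,c,d)$ be the multiset formed by $0,0$, the twelve numbers
\begin{equation}\label{eq:weights}
\begin{gathered}
a,\ b\,;\quad a+b,\ b+c\,;\quad a+b+c,\ b+c+d\,;\quad a+b+c+d,\ a+2b+c\,;\\
a+2b+c+d\,;\quad a+2b+2c+d\,;\quad a+3b+2c+d\,;\quad 2a+3b+2c+d,
\end{gathered}
\end{equation}
and their negatives. These are the weights of $\rr$ on the cocharacter whose values on the simple roots are $a,b,c,d$. The semicolons separate the heights $1,\dots,8$.

Following the method of Chenevier and Renard \cite{CR}, Shan \cite{Shan} counts the level one automorphic representations of the definite form of $\Ff$. Assuming the existence of the Langlands group of $\Z$ and Arthur's multiplicity formula for $\Ff$, he deduces the number of level one cuspidal representations of $\GL_{26}$ with weights $\HT(a,b,c,d)$ and Sato--Tate group $\Ff$. Without those conjectures, even the following was open.

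\begin{prob}\label{q}
Does $\GL_{26}$ over $\Q$ have an algebraic cuspidal representation of level one and of type $\Ff$?
\end{prob}

To our knowledge no example was known at any level. As observed in \cite{FKP}, the usual potential automorphy theorems do not apply to $\Ff$, because all its nontrivial representations have a repeated weight. We answer Question~\ref{q} for a positive proportion of all weights.

\begin{defi}\label{def:adm}
A quadruple $(a,b,c,d)$ of positive integers is \emph{admissible} if its entries are pairwise distinct and congruent to $11$ modulo $70$, and the largest is at most twice the smallest.
\end{defi}

\begin{introthm}[\S\ref{s:descent}]\label{thmA}
Let $p=71$, fix $\iota:\overline{\Q}_p\simeq\C$, and let $(a,b,c,d)$ be admissible. There exist
\begin{itemize}
\item a self-dual, algebraic, cuspidal automorphic representation $\pi$ of $\GL_{26}$ over $\Q$, unramified at every prime, with weights $\HT(a,b,c,d)$,
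\item and a continuous homomorphism $\rho:\mathrm{Gal}(\overline{\Q}/\Q)\to\Ff(\overline{\Q}_p)$ with Zariski dense image, unramified outside $p$ and crystalline at $p$, with Hodge--Tate weights $\HT(a,b,c,d)$,
\end{itemize}
such that for every prime $\ell\neq p$ the Satake parameter of $\pi_\ell$ is $\iota\,\rr(\rho(\Frob_\ell))^{\mathrm{ss}}$.
\end{introthm}

In particular the degree $26$ $L$-function of $\rho$ is entire and has a functional equation of conductor one.

\begin{ex}
The quadruple $(291,221,361,431)$ is admissible. It gives a representation of motivic weight $4796$.
\end{ex}

\begin{rmk}
If the Langlands group of $\Z$ exists, the Sato--Tate group of $\pi$ in the sense of \cite{Shan} is the compact group $\Ff$. Indeed it is connected, semisimple and irreducible in dimension $26$, and the Satake parameters show that its rank is $4$. We do not prove Shan's exact formula, and our weights do not include his first example, of motivic weight $36$.
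\end{rmk}

\begin{rmk}
No conjecture is assumed. The results that we quote are stated in \S\S\ref{s:inputs}, \ref{s:ord} and \ref{s:sen}, and some of them are recent preprints. In particular we use the endoscopic classification for unitary groups, whose last missing ingredients are supplied by \cite{AGIKMS} and \cite{HD}.
\end{rmk}

\subsection{A family through the principal parameter of $\Delta$}

As in \cite{Pat}, we start from a modular form, here Ramanujan's $\Delta$, and the principal homomorphism $\mathrm{PGL}_2\to\Ff$. On $\GL_{26}$ this gives $\Sym^{16}\Delta\oplus\Sym^8\Delta$, which is automorphic by Newton and Thorne \cite{NT21}. It is reducible, and the lifting theorem of \cite{Tho15} for residually reducible representations needs a Steinberg place. A representation of type $\Ff$ has none.

Nine of the Hodge--Tate weights of this sum are repeated. We therefore deform it, over an imaginary quadratic field, as an ordinary representation for a parabolic subgroup $P$ with Levi factor $\GL_2^9\times\GL_1^8$. The resulting space $X$ has dimension at least $35$. Its reducible locus has dimension at most $26$ at the starting point $x_0$.

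\begin{introthm}[Theorem~\ref{thm:proaut}]\label{thmB}
Every irreducible component of $X$ through $x_0$ lies in the support of the $P$-ordinary completed cohomology of $\mathrm{U}(25,1)$.
\end{introthm}

The proof follows the connectedness strategy of Skinner and Wiles \cite{SW}, in the form given by Pan \cite{PanFM} using the work of Pa\v{s}k\=unas \cite{Pas}. Ordinary families with $\GL_2(\Q_p)$-blocks were introduced by Breuil and Ding \cite{BD,Ding}. We patch at a point of characteristic zero, as in \cite{NT23}.

\subsection{Classicality in an irregular weight}

\begin{introthm}[Theorem~\ref{thm:classical}]\label{thmC}
Let $x$ be an irreducible point in this support. Suppose that its graded pieces at $p$ are, in order, direct sums of crystalline characters $\chi_1,\dots,\chi_{26}$. Suppose that $\chi_{13}=\chi_{14}$, and that at every other step the Hodge--Tate weight increases by at least $15$. Then $x$ comes from a classical automorphic form on $\mathrm{U}(25,1)$.
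\end{introthm}

The idea that the Sen operator detects classical forms of irregular weight is due to Pan \cite{PanLA} for modular curves. It was carried out for $\mathrm{GSp}_4$ by Boxer, Calegari, Gee and Pilloni \cite{BCGP}; see also \cite{Jiang} for Hilbert modular forms. We use the geometric Sen theory of Rodr\'iguez Camargo \cite{RC}. In our situation the two characters of equal weight coincide, and no multiplicity one statement is available. We deal with this by moving in the patched family. We also replace the computation of a Cousin map by a translation functor.

The Galois deformation spaces are studied in \S\ref{s:galois} and the completed cohomology in \S\ref{s:coh}. Theorem~\ref{thmB} is proved in \S\ref{s:patch}, Theorem~\ref{thmC} in \S\ref{s:class}, and Theorem~\ref{thmA} in \S\ref{s:final}.

\section{Deformations of the principal parameter}\label{s:galois}

In this section we define the space $X$ and a family of $\Ff$-valued representations inside it.

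\subsection{The residual representation}\label{s:residual}

\begin{notation}
Throughout, $p=71$. We let $E/\Q_p$ be a finite extension, enlarged when necessary, with ring of integers $\OO$ and uniformizer $\varpi$. We write $G_F$ for the absolute Galois group of $F$, and $D=G_{\Q_p}$. The cyclotomic character $\eps$ has Hodge--Tate weight $-1$ and reduction $\omega$. Frobenius elements are geometric, and they correspond to uniformizers in class field theory.
\end{notation}

Let $\rho_\Delta:G_\Q\to\GL_2(\Z_p)$ be attached to $\Delta$, with determinant $\eps^{-11}$. Its reduction is surjective \cite{SwD}. It is ordinary, because $\tau(71)=9791485272\equiv19\pmod{71}$. Let $\rho_0:G_\Q\to\Ff(\Z_p)$ be its composition with the principal homomorphism. Writing $S^{2m}=\Sym^{2m}\rho_\Delta\otimes\det^{-m}$, we have
\[
\rr\circ\rho_0=S^{16}\oplus S^8,\qquad \mathfrak f_4=S^2\oplus S^{10}\oplus S^{14}\oplus S^{22},
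\]
and all these summands are absolutely irreducible modulo $p$.

Let $\mathcal K$ be the set of fields $K=\Q(\sqrt{-\ell_0})$, where $\ell_0\equiv7\pmod 8$ is a prime different from $p$ and $\bar\rho_\Delta(\Frob_{\ell_0})$ is conjugate to $\mathrm{diag}(2,-2)$. Such an $\ell_0$ is a non-square modulo $p$ and is not $\pm1$ modulo $p$. In particular $p$ splits in $K$. For every prime $\ell\ne p$, the Chebotarev theorem gives infinitely many such $\ell_0\equiv-1\pmod{8\ell}$. So \emph{every prime splits in infinitely many fields of $\mathcal K$.}

We fix $K\in\mathcal K$ until \S\ref{s:descent}, and view $D$ as a decomposition group in $G_K$. Let $\psi_0$ be the $p$-adic avatar of a Hecke character of conductor $(\sqrt{-\ell_0})$ which sends a principal ideal $(\alpha)$ to $\bigl(\frac{\alpha}{\sqrt{-\ell_0}}\bigr)\alpha$. Then $\psi_0\psi_0^{\mathbf c}=\eps^{-1}$, where $\mathbf c$ is complex conjugation. Put $\psi=\psi_0^{25}$.

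A \emph{polarized} representation is a representation $r$ of $G_K$ with a perfect symmetric pairing such that $\langle r(g)u,r(\mathbf cg\mathbf c)u'\rangle=\eps(g)^{-25}\langle u,u'\rangle$. It extends to a homomorphism from $G_\Q$ to the group $\mathcal G_{26}$ of \cite[\S2.1]{CHT}, and so $\ad r$ is a $G_\Q$-module. In rank $26$, the $\mathbf c$-invariants of $\ad r$ have rank $325$. Any $\Ff$-valued $\rho$ gives a polarized representation
\[
r(\rho)=(\rr\circ\rho)|_{G_K}\otimes\psi,\qquad\langle u,u'\rangle=(u,\rr\rho(\mathbf c)u'),
\]
where $(\,,)$ is the invariant quadratic form. Let $\bar r$ be the reduction of $r(\rho_0)$. It is an orthogonal sum of absolutely irreducible pieces of dimensions $17$ and $9$. So it is Schur in the sense of \cite{CHT}, and $H^0(G_\Q,\ad\bar r)=0$.

The restriction $\bar r|_D$ has an increasing filtration with graded pieces $\gr_i\bar r$, $-8\le i\le8$. The dimension $n_i$ of $\gr_i\bar r$ is $2$ for $|i|\le4$ and $1$ otherwise. The group $D$ acts on it by a scalar character, equal to $\bar\psi\omega^{-11i}$ on inertia. Let $P\subset\GL_{26}$ be the block upper triangular subgroup of type $(n_i)$. Its Lie algebra $\mathfrak p$ has dimension $360$ and codimension $316$.

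Since $11\cdot19\equiv-1\pmod{70}$, we have $\omega^{11i}\notin\{1,\omega\}$ for $0<|i|\le16$. Also, Frobenius at the place of $K$ above $\ell_0$ has eigenvalues $\pm1$ on $\ad\bar r$. Local duality now gives, for every subquotient $W$ of $\ad\bar r|_D$,
\begin{equation}\label{eq:generic}
H^2(D,W)=0,\qquad H^0(D,\ad\bar r/\mathfrak p)=0,\qquad H^2(G_{\Q_{\ell_0}},\ad\bar r)=0.
\end{equation}

\subsection{Two lemmas on images}

Fix a primitive $35$th root of unity $\zeta\in\Z_p$.

\begin{lemma}\label{lem:image}
Let $\Gamma\subset\GL_{26}(\OO)$ be a closed subgroup whose reduction contains the principal $\PSL_2(\F_p)$ as a normal subgroup. Let $H$ be its Zariski closure over $\overline E$.
\begin{enumerate}
\item The reduction of $\Gamma\cap H^\circ$ contains $\PSL_2(\F_p)$.
\item If $\Gamma$ is absolutely irreducible, so is $H^\circ$. Moreover, the closed commutator subgroup of $\Gamma$ contains an element $\gamma$ of order $35$ with $\zeta^8$ as a simple eigenvalue, and the $\Gamma$-conjugates of the corresponding projector span $\mathrm M_{26}(E)$.
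\end{enumerate}
\end{lemma}

\begin{proof}
The group $H/H^\circ$ is a quotient of a finite subgroup of $H$. Since $26<(p-1)/2$, it has a normal Sylow $p$-subgroup by \cite{FT}. So the simple group $\PSL_2(\F_p)$ is not one of its subquotients, which proves (1).

If $\Gamma$ is irreducible, the constituents for $H^\circ$ have equal dimensions. By (1) these dimensions lie in $\{9,17,26\}$, so $H^\circ$ is irreducible. The closed commutator subgroup of $\Gamma\cap H^\circ$ still has reduction containing $\PSL_2(\F_p)$. So it contains an element $\gamma$ of order $35$ with eigenvalues $\zeta^i$, $|i|\le8$, of multiplicities $n_i$.

Choose a maximal torus of $H^\circ$ containing $\gamma$, and let $\mu$ be the weight with $\mu(\gamma)=\zeta^8$. If $\mu$ were not extremal, $\mu+\beta$ and $\mu-\beta$ would be weights for some root $\beta$. We would get $i+j\equiv16\pmod{35}$ with $-8\le i,j\le7$, which is impossible. So the projector is the tensor product of a highest weight vector with a lowest weight vector of the dual. Such a vector generates the tensor product under $H^\circ$.
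\end{proof}

The next lemma is a special case of results of Nekov\'a\v{r} \cite{Nek}.

\begin{lemma}\label{lem:CH}
Let $r:\Gamma\to\GL_{26}(\overline E)$ have Zariski dense image. Let $V$ be a finite-dimensional representation of $\Gamma$ on which each $g$ is killed by the characteristic polynomial of $r(g)$. Then $V$ is a direct sum of copies of $r$.
\end{lemma}

\begin{proof}
The hypothesis extends to the Zariski closure $H$ of $\Gamma$ in $\GL_{26}\times\GL(V)$. The kernel $H'$ of $H\to\GL_{26}$ is unipotent, so $H=H'\rtimes\GL_{26}$. The weights of $\GL_{26}$ on $V$ are weights of the standard representation, so $V|_{\GL_{26}}$ is a sum of copies of it. If $H'\ne1$, the subrepresentation $\mathrm{Lie}\,H'\subset\End V$ has a vector of weight zero. Then some $u\neq1$ in $H'$ commutes with a regular diagonal element $t$. The element $tu$ is not semisimple but is killed by a separable polynomial, a contradiction.
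\end{proof}

\subsection{$P$-ordinary deformations}

Choose an element of inertia in $D$ which generates a closed subgroup of order prime to $p$ on which $\omega$ is surjective. It acts on the $\gr_i\bar r$ by distinct scalars. Let $e_i\in\OO[[D]]$ be the corresponding idempotents. A lift $r$ of $\bar r$ is \emph{$P$-ordinary} if
\[
r(e_i\,g\,e_j)=0\qquad(g\in D,\ i>j).
\]
This means that $r|_D$ has a filtration lifting that of $\bar r$, with graded pieces $\gr_ir=e_ir$.

Let $R$ be the universal ring for polarized $P$-ordinary deformations of $\bar r$ unramified outside $p\ell_0$. Put $X=\Spec R[1/p]$. A closed point $x$ gives a representation $r_x$, and we call $x$ \emph{irreducible} if $r_x$ is absolutely irreducible. Let $x_0$ be the point given by $r(\rho_0)$. As $\bar r$ is Schur, $R$ is finite over the closed subring generated by traces \cite[Proposition 3.29]{Tho15}.

\begin{prop}\label{prop:X}
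\begin{enumerate}
\item If the irreducible components of $X$ through $x_0$ are divided into two nonempty sets, the two unions meet in dimension at least $34$ at $x_0$.
\item The reducible points are the closed points of a closed subset $X^{\mathrm{red}}$, which has dimension at most $26$ at $x_0$. No other point of $X$ has the same trace as $x_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By the global Euler characteristic formula, the deformation ring with no condition at $p$ has a presentation over $\OO$ with $676-325=351$ more variables than relations. By \eqref{eq:generic}, the lifting ring of $\bar r|_D$ and its $P$-ordinary quotient are formally smooth, and the latter has codimension $316$. So $R$ has a presentation with $35$ more variables than relations. Apply Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} to the completed local ring at $x_0$.

(2) A nonzero proper subrepresentation of $r_x$ has dimension $17$ or $9$, and the quotient is irreducible of the other dimension. So it is not isotropic, and $r_x$ is an orthogonal sum. An idempotent of $\OO[[G_K]]$ lifting the projector onto one summand of $\bar r$ shows that the lattice splits as well. Thus $X^{\mathrm{red}}$ is the generic fibre of $R_{17}\widehat\otimes R_9$, where $R_n$ is the ordinary deformation ring of the summand of dimension $n$. Its points are determined by their traces.

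A tangent vector to $R_n[1/p]$ at $x_0$ deforms $n$ characters of inertia at $p$. If these are constant, the deformation is ordinary with constant weights which differ by at least $11$, so it is crystalline. At $\ell_0$ every class is unramified, by \eqref{eq:generic}. So the vector lies in the adjoint Bloch--Kato Selmer group over $\Q$ of $S^{n-1}|_{G_K}$. This representation is automorphic \cite{NT21} and has enormous image, so the Selmer group vanishes by \cite[Theorem A]{NT23}. Hence the tangent space of $X^{\mathrm{red}}$ at $x_0$ has dimension at most $17+9$.
\end{proof}

\subsection{$\Ff$-valued deformations}\label{s:F4}

Let $R_{\Ff}$ be the universal $\OO$-algebra for $\Ff$-valued deformations of $\bar\rho_0$ which are unramified outside $p$ and send $D$ into a Borel subgroup lifting the one given by the ordinary line of $\Delta$. The $(-1)$-eigenspace of $\mathbf c$ on $\mathfrak f_4$ has dimension $2+6+8+12=28$. By \eqref{eq:generic}, the condition at $p$ is given by $24$ equations. As above, every irreducible component of $\Spec R_{\Ff}$ has Krull dimension at least $1+28-24=5$.

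The four simple roots give characters of inertia, hence a map $\Lambda_{\Ff}=\OO[[\Z_p^4]]\to R_{\Ff}$. A quadruple of integers congruent to $11$ modulo $70$ defines a point of $\Lambda_{\Ff}$, at which these characters are $\eps^a,\eps^b,\eps^c,\eps^d$.

For such a deformation $\rho$, the height filtration of $\rr$ makes $r(\rho)$ $P$-ordinary. The piece $\gr_ir(\rho)$ is the direct sum of the characters given by the weights of height $-i$, twisted by $\psi$. In particular
\begin{equation}\label{eq:zero}
\gr_0r(\rho)=\psi|_D\oplus\psi|_D.
\end{equation}
The resulting map $R\to R_{\Ff}$ is surjective, because $\mathfrak f_4$ is a direct summand of $\ad\bar r$. We fix an irreducible component $Z$ of $\Spec R_{\Ff}$ containing $\rho_0$.

\section{Completed cohomology of $\mathrm U(25,1)$}\label{s:coh}

In this section we define the $P$-ordinary completed cohomology, bound the dimension of its support from below, and show that it contains $x_0$.

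\subsection{The Shimura variety}\label{s:inputs}

Let $G$ be the unitary group of the sum of a hyperbolic plane and the standard definite Hermitian space of dimension $24$ over $K$. It has signature $(25,1)$, it is quasi-split at all primes, and $G(\Q_p)=\GL_{26}(\Q_p)$. Its proper rational parabolic subgroups have Levi factor $\mathrm{Res}_{K/\Q}\mathbb G_m\times\mathrm U(24)$. Its Shimura varieties $\Sh$ are of abelian type, have dimension $25$, and are defined over $K$. We fix a neat tame level which is hyperspecial away from $\ell_0$, and at $\ell_0$ is small enough for (R4) below and for the proof of Proposition~\ref{prop:x0}.

For a place $w\nmid p\ell_0$ of $K$, let $P_w$ be the Hecke polynomial whose roots are $q_w^{25/2}$ times the Satake parameters of the base change. Let $\mathbb T$ be the $\OO$-algebra generated by the coefficients of the $P_w$, and $\m$ the ideal attached to $\bar r$. We use the following results.

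\begin{itemize}
\item[(R1)] A discrete automorphic representation $\pi$ of the unitary group of a Hermitian space has a base change $\Pi=\boxplus_i\Pi_i[m_i]$, with $\Pi_i$ cuspidal and conjugate self-dual. It matches $\pi$ at almost all places and has the corresponding infinitesimal character. If all $m_i=1$, then $\Pi_w\simeq\pi_\ell$ at all split places, and the $\pi$ with base change $\Pi$ are given by Arthur's multiplicity formula \cite{Mok,KMSW,CZ,AGIKMS,HD}.
\item[(R2)] A regular algebraic, essentially conjugate self-dual, cuspidal representation of $\GL_n$ over $K$ is essentially tempered and has a Galois representation. The latter has sign $+1$, is de Rham with the expected weights, and satisfies local-global compatibility at all finite places \cite{CH,BC,Car}.
\item[(R3)] Let $\ell_1\nmid 2p\ell_0$ be split in $K$, and suppose that no two eigenvalues of $\bar r$ at a Frobenius above $\ell_1$ have ratio $\ell_1$. Since $p>26$, at every level hyperspecial at $\ell_1$ we have $H^i(\Sh,\overline\F_p)_\m=0$ for $i<25$ and $H^i_c(\Sh,\overline\F_p)_\m=0$ for $i>25$ \cite{YZ}.
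\item[(R4)] At a split place $w\nmid p$ of hyperspecial level, the torsion cohomology of $\Sh$ is unramified and $P_w(\Frob_w)=0$ on it \cite{DHKZ}. There are two conjugate Shimura data for $G$, and we choose the one which gives $P_w$ and not $P_{\bar w}$.
\end{itemize}

For $\ell_1$ we take a split prime with $\bar\rho_\Delta(\Frob_{\ell_1})=\mathrm{diag}(2,2)$. A system of eigenvalues in the mod $p$ cohomology of the Borel--Serre boundary comes from the Levi factor, so its Galois representation has a constituent of dimension one. Hence $H_{c,\m}^*=H^*_\m$, and by (R3) this is concentrated in degree $25$. It follows that
\[
\widetilde H=\varinjlim_{\text{level at }p}H^{25}(\Sh,E/\OO)_\m
\]
is an admissible representation of $\GL_{26}(\Q_p)$ whose dual is projective over $\OO[[\GL_{26}(\Z_p)]]$. In characteristic zero only cuspidal representations contribute at $\m$. For them the shape $17+9$ of $\bar r$ forces $m_i=1$ in (R1).

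Everything in \S\S\ref{s:inputs}--\ref{s:lgc} remains true with additional level at finitely many split primes other than $\ell_1$.

\subsection{The $P$-ordinary part}\label{s:ord}

Let $T\subset B=TN$ be the diagonal and upper triangular subgroups of $\GL_{26}(\Q_p)$, and $L=\prod_i\GL_{n_i}(\Q_p)$, which has dimension $44$. A subscript $0$ denotes integral points. Let $\Lambda$ be the Iwasawa algebra of the pro-$p$ part of $T_0$. To a unitary character $\delta$ of $T$, and to a weight $\nu\in\Z^{26}$, we attach
\begin{equation}\label{eq:norm}
\chi_j=\delta_j\eps^{1-j}:D\to E^\times,\qquad h_j(\nu)=j-1-\nu_j\qquad(1\le j\le26).
\end{equation}
If $\delta|_{T_0}=\nu$, then $\chi_j$ is crystalline of weight $h_j(\nu)$. The block $i=0$ occupies the positions $13$ and $14$.

Let $\bar\delta$ be the character for which the $\bar\chi_j$ are the graded pieces of $\bar r|_D$. Let $\bar\pi$ be the principal series of $L$ with ordinary part $\bar\delta$. Its nine $\GL_2$-factors correspond to scalar Galois representations, so each is irreducible and alone in its block. The Gelfand--Kirillov dimension of $\bar\pi$ is $9$.

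Let $\mathfrak C$ be the category dual to that of locally admissible $\OO$-torsion representations of $L$ whose irreducible subquotients are all $\bar\pi$. Let $\mathcal Z$ be the completed tensor product of the pseudo-deformation rings of the $\gr_i\bar r$, with universal pseudo-characters $t_i$. We need the following part of the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, normalized as in \eqref{eq:norm}. See \cite{Pas}, and \cite[\S3]{PanFM}, \cite[Appendix B]{GN} for products. As $p$ is odd, the central character may be allowed to vary, by twisting.

\begin{itemize}
\item[(P1)] The ring $\mathcal Z$ acts functorially on $\mathfrak C$. There is an equivalence $\mathbf m$ from $\mathfrak C$ to compact modules over a finite $\mathcal Z$-algebra. It takes duals of admissible representations to finitely generated modules.
\item[(P2)] Consider a nonzero admissible unitary Banach representation in this block, on which $\mathcal Z$ acts through a point where every $t_i$ is a sum of characters. It has a $(B\cap L)$-ordinary eigenvector, whose $\chi_j$ are these characters in some order within each block.
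\item[(P3)] In a unitary Banach representation of this block, consider a subrepresentation which is the tensor product of an irreducible generic unramified representation and an irreducible algebraic one. The ring $\mathcal Z$ acts on it through the traces of the corresponding crystalline representations.
\end{itemize}

Let $M\in\mathfrak C$ be the dual of the summand of Emerton's ordinary part $\Ord_P\widetilde H$ \cite{Eme} in this block. It is finite and projective over $\OO[[L_0]]$, see \cite[\S4]{BD}. Let $M^B$ be the dual of the $(B\cap L)$-ordinary part of $M^\vee$. It is the dual of $(\Ord_B\widetilde H)_{\bar\delta}$, and is finite and free over $\Lambda$. The action of $T$ defines characters $\chi_j$ of $D$ with values in $\End M^B$. The functor $M\mapsto M^B$ is right exact. The group $G_K$ acts on both modules through \'etale cohomology. Relations between its elements are written on the cohomology, and hold on duals after transposition.

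By the support of an object of $\mathfrak C$ we mean that of its image under $\mathbf m$. The following argument is taken from \cite{GN} and \cite[\S3.6]{PanFM}.

\begin{lemma}\label{lem:dim}
Let $A$ be a complete Noetherian local algebra over $\mathcal Z[[\Z_p^s]]$, with finite residue field, acting on $M'\in\mathfrak C$. Suppose that $\mathbf m(M')$ is finite over $A$, and that $M'$ is finite and projective over $\OO[[\Z_p^s\times L_0]]$. Then each irreducible component of $\Supp M'$ is flat over $\OO$, of Krull dimension at least $36+s$.
\end{lemma}

\begin{proof}
Flatness is clear. Given a component of dimension $k$, choose $f\in A$ such that the support of $M''=fM'$ is that component. As a nonzero submodule of a projective module, $M''$ has dimension $1+s+44$ over the Iwasawa algebra. Let $y_1,\dots,y_k$ be a system of parameters for the component. By (P1), $M''/(y_1,\dots,y_k)$ has finite length in $\mathfrak C$, so it has dimension at most $9$. Each $y_j$ lowers the dimension by at most one \cite[Appendix A]{GN}. Hence $45+s-k\le9$.
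\end{proof}

\subsection{Local-global compatibility}\label{s:lgc}

Let $\mathbf T$ be the closure of the image of $\mathbb T$ in $\End M$.

\begin{prop}\label{prop:lgc}
There is a continuous pseudo-character $t:G_K\to\mathbf T$ of dimension $26$, with characteristic polynomial $P_w$ at $\Frob_w$, which has the following properties.
\begin{enumerate}
\item Every closed point of $\Spec\mathbf T[1/p]$ is the trace of a point of $X$. For $g\in D$, $g'\in G_K$ and $i>j$,
\begin{equation}\label{eq:trace}
t(\mathbf cg'\mathbf c)=\eps(g')^{-25}\,t(g'^{-1}),\qquad t(e_i\,g\,e_j\,g')=0.
\end{equation}
\item We have $t(e_ig)=t_i(g)$ on $M$. In particular $\mathbf m(M)$ is finite over $\mathbf T$.
\item On $M$, every $g\in G_K$ is killed by its characteristic polynomial for $t$.
\item On the dual of $M^B$ we have $e_ige_j=0$ for $g\in D$ and $i>j$. The group $D$ acts by $\chi_k$ on a graded piece in position $k$. On a graded piece in positions $k,k+1$,
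\begin{equation}\label{eq:ordrel}
(g-\chi_k(g))\,(g'-\chi_{k+1}(g'))=0\qquad(g,g'\in D).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
For (1) and (2) we argue as in \cite[\S\S6--7]{BD} and \cite[\S3.5]{PanFM}. The Banach space dual to $M$ is a direct summand of a power of $\mathcal C^0(L_0,E)$, so its $L_0$-algebraic vectors are dense. We may twist by powers of the block determinants which are $p$-adically close to $1$. So it suffices to use highest weights $\nu$ which are dominant and regular for $\GL_{26}$.

By the control theorem \cite[\S4]{BD}, such vectors come from cuspidal representations $\pi$ of cohomological weight $\nu$. They lie in sums of subrepresentations $\pi_L\otimes V_{L,\nu}$, where $\pi_L$ is the part of the Jacquet module of $\pi_p$ for which the centre of $L$ acts unitarily on this product. By (R1) and (R2), $\pi_p$ is tempered and $\pi$ has a Galois representation $r_\pi$. The condition on the centre says that the Newton and Hodge polygons of $r_\pi|_D$ meet at the ends of the blocks. So $\pi_L$ is generic and unramified, and $r_\pi|_D$ has a filtration whose graded pieces are the crystalline representations corresponding to $\pi_L\otimes V_{L,\nu}$; see \cite[\S5]{BD}.

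By (P3) their traces are the values of the $t_i$. In particular they lift the $\gr_i\bar r$ in the right order. Since the constituents of $r_\pi$ have sign $+1$ and $\bar r$ is Schur, $r_\pi$ is a point of $X$ by \cite[\S2.1]{CHT}. These points are dense in the reduced ring $\mathbf T$. This gives $t$, the identities \eqref{eq:trace}, and (2). The rest of (1) holds because $\Spec R$ is finite over the space of pseudo-characters, so has closed image. Part (3) follows from (R4) and the Chebotarev theorem.

For (4) it is again enough to treat a Hecke and $T$-eigenspace $V$ of dominant regular weight. It is de Rham, as part of the \'etale cohomology of $\Sh$ \cite{DLLZ}. By (3), each $g\in D$ is killed on $V$ by $\prod_j(g-\chi_j(g))$. The $\chi_j$ have distinct Hodge--Tate weights, so the constituents of $V|_D$ are among them. There is no nontrivial de Rham extension with subobject $\chi_k$ and quotient $\chi_j$ for $k>j$. Hence $V|_D$ has an increasing filtration whose $j$th piece has only $\chi_j$ as a constituent. The $g$ with distinct $\chi_j(g)$ are dense in $D$ and act semisimply, so $D$ acts on this piece by $\chi_j$. This implies (4).
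\end{proof}

Let $X^{\mathrm{aut}}\subset X$ be the closed set of points whose trace lies in $\Supp M=\Spec\mathbf T$.

\subsection{The endoscopic point}

\begin{prop}\label{prop:x0}
The point $x_0$ lies in $X^{\mathrm{aut}}$, and $X^{\mathrm{aut}}$ has dimension at least $35$ there.
\end{prop}

\begin{proof}
Let $f_n$ be the level one eigenform of weight $12+70p^{2n}$ in the Hida family of $\Delta$. Let $\eta=(\psi_0/\psi_0^{\mathbf c})^{k}$, where $k$ is even and is chosen so that $\bar\eta=1$ and $\eta|_D$ has positive Hodge--Tate weight. The traces of
\[
r_n=\bigl(S^{16}(f_n)\oplus S^8(f_n)\otimes\eta^{p^n}\bigr)\otimes\psi
\]
converge to that of $x_0$. For large $n$ the weight of $\eta^{p^n}$ is less than $11+70p^{2n}$. Then $r_n|_D$ is ordinary with distinct weights, and the order of its characters is compatible with the blocks.

By \cite{NT21}, $r_n$ is attached to a generic parameter $\Pi_{17}\boxplus\Pi_9$ for $G$ with regular algebraic infinitesimal character. At primes other than $\ell_0$ we take the unramified member of the local packet. The character $\eta$ is trivial at $\ell_0$, so the packet there consists of constituents of a tamely ramified principal series. These have fixed vectors under a compact open subgroup independent of $n$, and we take any of them.

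The multiplicity formula imposes one sign condition. The $26$ discrete series of $\mathrm U(25,1)$ in the archimedean packet correspond to the choice of one of the $26$ weights. The sign changes according as this weight belongs to $\Pi_{17}$ or to $\Pi_9$. So some choice is automorphic. It contributes an ordinary vector of residual character $\bar\delta$ to the cohomology at $\m$, so $\tr r_n\in\Supp M$. In the limit, $x_0\in X^{\mathrm{aut}}$.

By Lemma~\ref{lem:dim} with $s=0$, the generic fibre of $\Supp M$ has dimension at least $35$ at $\tr r_{x_0}$. The map from $X^{\mathrm{aut}}$ to this generic fibre is finite and surjective, and $x_0$ is alone in its fibre.
\end{proof}

\section{Patching at an irreducible point}\label{s:patch}

In this section we prove Theorem~\ref{thmB}, together with the property of the Sen operator needed for Theorem~\ref{thmC}. Except in \S\ref{s:conn}, $x$ is a fixed irreducible closed point of $X^{\mathrm{aut}}$, defined over $\OO$.

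\subsection{Taylor--Wiles primes}

Let $K_0$ be the field cut out by $\bar r$ and $\omega$ over $K$. For a finite set $Q$ of primes, let $\Gamma_Q$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $K_0$ unramified outside $p$, $\ell_0$ and $Q$. Let $\pr\in\OO[[\widehat\Z]]$ be the idempotent of the residual character $1\mapsto\bar\zeta^8$. It can be evaluated at any element of a profinite group.

\begin{lemma}\label{lem:TW}
There are $\gamma_1,\dots,\gamma_s\in G_{K(\zeta_{p^\infty})}$ such that $\bar\zeta^8$ is a simple eigenvalue of each $\bar r(\gamma_j)$, and the map
\[
H^1(\Gamma_\emptyset,\ad r_x(1))\otimes E\longrightarrow E^s,\qquad\xi\longmapsto\bigl(\tr(r_x(\pr\gamma_j)\,\xi(\gamma_j))\bigr)_j
\]
is injective.
\end{lemma}

\begin{proof}
It suffices to detect one class $\xi\neq0$ at a time. Let $K_\infty$ be the field cut out by $r_x$ and $\eps$ over $K$. Its Galois group over $\Q$ is a $p$-adic Lie group whose Lie algebra is reductive and acts semisimply on $\ad r_x(1)\otimes E$. There are no invariants under an open subgroup, by Lemma~\ref{lem:image}(2) and a comparison of determinants. So $H^1$ of the Lie algebra, hence of the group, vanishes.

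Thus $\xi(G_{K_\infty})$ spans a nonzero subspace stable under conjugation. By Lemma~\ref{lem:image}(2) there are $\gamma\in G_{K(\zeta_{p^\infty})}$ with the required eigenvalue and $g\in G_{K_\infty}$ such that $\tr(r_x(\pr\gamma)\xi(g))\ne0$. One of $\gamma$ and $g\gamma$ detects $\xi$.
\end{proof}

For each $n\geq1$ choose a set $Q_n$ of $s$ primes $q_{j,n}\equiv1\pmod{p^n}$, split in $K$. We require their Frobenius elements $\varphi_{j,n}$ to agree with $\gamma_j$ on $K_0$ and to converge to $\gamma_j$ in $\Gamma_\emptyset$. At $q_{j,n}$ we take as level the kernel of the map from the parahoric subgroup of type $(25,1)$ to $\Z/p^n$ given by the last diagonal entry. We localize at the eigenvalue $\bar\zeta^8$ of the corresponding Hecke operator. The construction of \S\ref{s:ord} gives $M_n\in\mathfrak C$.

Since that eigenvalue is simple modulo $p$, the usual local arguments apply \cite[\S3]{CHT}. The module $M_n$ is finite and projective over $\OO[(\Z/p^n)^s][[L_0]]$, and its coinvariants under $(\Z/p^n)^s$ are $M$, compatibly with all actions. The $j$th generator of $(\Z/p^n)^s$ acts as $u_j=t(\sigma_{j,n})-25$ for a generator $\sigma_{j,n}$ of tame inertia, and
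\begin{equation}\label{eq:TW}
t\Bigl(\bigl(\sigma_{j,n}-1-(u_j-1)\pr\varphi_{j,n}\bigr)\,g\Bigr)=0\qquad(g\in G_K).
\end{equation}
The action of $G_K$ on $M_n$ factors through $\Gamma_{Q_n}$, by (R4) and Proposition~\ref{prop:lgc}(3).

\subsection{The patched module}

The groups $\Gamma_{Q_n}$ have boundedly many generators. Choose a finitely generated profinite group $\Phi$, containing $D$, $\mathbf c$ and elements $\sigma_1,\dots,\sigma_s$, with surjections $\Phi\to\Gamma_{Q_n}$ respecting these data and lifting one fixed map $\Phi\to\Gamma_\emptyset$. Let $\Phi_K$ be its subgroup of index two given by $K$.

The pseudo-deformation ring $R_\Phi$ of $\tr\bar r$ for $\Phi_K$ is Noetherian \cite{Che}. Let $\m_\Phi$ be its maximal ideal. Let $R_n$ be its quotient over which $t$ factors through $\Gamma_{Q_n}$ and satisfies \eqref{eq:trace} and \eqref{eq:TW}. Define $R_\emptyset$ in the same way. It is a quotient of every $R_n$, and $u_j=1$ in it.

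For fixed $k$, the objects $M_n/\m_\Phi^k$ of $\mathfrak C$ have bounded length. Together with their actions of $R_\Phi$ and $\Phi_K$ they fall into finitely many isomorphism classes, by (P1). A diagonal argument gives a subsequence along which the $R_n/\m_\Phi^k$ and $M_n/\m_\Phi^k$ stabilize compatibly. We may also assume that lifts of the $\varphi_{j,n}$ converge in $\Phi$, and that the kernels of $\Phi\to\Gamma_{Q_n}$ stabilize modulo each open normal subgroup.

In the limit we obtain a quotient $\Gamma_\infty$ of $\Phi$, a quotient $R_\infty$ of $R_\Phi$, and an $R_\infty$-module $M_\infty\in\mathfrak C$, with the following properties.
\begin{itemize}
\item The pseudo-character over $R_\infty$ factors through $\Gamma_\infty$, and satisfies \eqref{eq:trace} and the limit of \eqref{eq:TW}.
\item The module $M_\infty$ is finite and projective over $\OO[[\Z_p^s\times L_0]]$, the module $\mathbf m(M_\infty)$ is finite over $R_\infty$, and $M_\infty/(u_j-1)_j=M$.
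\item The module $M^B_\infty$ is finite and free over $\Lambda_\infty=\Lambda[[\Z_p^s]]$, and parts (2)--(4) of Proposition~\ref{prop:lgc} hold for $\Phi_K$.
\end{itemize}

\begin{prop}\label{prop:smooth}
The ring $R_\infty[1/p]$ is regular of dimension $35+s$ at $x$, and $\Supp M_\infty$ contains a neighbourhood of $x$. The tangent space at $x$ surjects onto $\bigoplus_iH^1(D,\ad\gr_ir_x)\otimes E$.
\end{prop}

\begin{proof}
Put $W=\ad r_x$ and $W_m=W/\varpi^m$. For $n$ large compared with $m$, let $\mathcal H_{m}\subset H^1(\Gamma_{Q_n},W_m)=H^1(\Gamma_\infty,W_m)$ consist of the classes whose value at $\sigma_j$ is a multiple of $r_x(\pr\gamma_j)$ for all $j$. This is a Selmer group with no condition at $p$ or $\ell_0$. The local condition at $q_{j,n}$ contains the unramified classes with index $|\OO/\varpi^m|$. Its annihilator consists of the unramified $\xi$ with $\tr(r_x(\pr\gamma_j)\xi(\varphi_{j,n}))=0$.

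By Lemma~\ref{lem:TW}, the dual Selmer group has order bounded independently of $m$, even when relaxed at $p$. By \eqref{eq:generic} and the Greenberg--Wiles formula,
\[
|\mathcal H_m|\le\text{const}\cdot|\OO/\varpi^m|^{676-325+s}.
\]
By Poitou--Tate duality, the cokernel of $\mathcal H_m\to H^1(D,W_m)$ is bounded. So $\mathcal H=(\varprojlim\mathcal H_m)\otimes E$ has dimension at most $351+s$ and surjects onto $H^1(D,W)\otimes E$.

By \eqref{eq:generic}, $\mathcal H$ then surjects onto $H^1(D,W/\mathfrak p)\otimes E$, which has dimension $316$. The kernel $\mathcal H^P$ has dimension at most $35+s$. It surjects onto $H^1(D,\mathfrak p)\otimes E$, and hence onto the space in the statement.

As $r_x$ is absolutely irreducible, a tangent vector of $R_\infty[1/p]$ at $x$ is the trace of a first order deformation of $r_x$, whose image spans the matrix algebra. The first identity in \eqref{eq:trace} says that its class lies in $H^1(\Gamma_\infty,W)\otimes E$. The second identity and \eqref{eq:TW} say that it lies in $\mathcal H^P$. On the other hand, $\Supp M_\infty$ has dimension at least $35+s$ at $x$, by Lemma~\ref{lem:dim}. So all the inequalities are equalities, and the proposition follows.
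\end{proof}

\subsection{Components through $x_0$}\label{s:conn}

\begin{thm}\label{thm:proaut}
Every irreducible component of $X$ through $x_0$ is contained in $X^{\mathrm{aut}}$.
\end{thm}

\begin{proof}
Let $x\in X^{\mathrm{aut}}$ be irreducible. In the patched space for $x$, $\Supp M$ is the part of $\Supp M_\infty$ where all $u_j=1$. By Proposition~\ref{prop:smooth} it contains a neighbourhood of $x$ in $\Spec R_\emptyset$. So $X^{\mathrm{aut}}$ contains every component of $X$ through $x$.

By Propositions~\ref{prop:x0} and \ref{prop:X}(2), some component through $x_0$ contains such a point $x$, and so lies in $X^{\mathrm{aut}}$. Suppose that another component through $x_0$ does not. By Proposition~\ref{prop:X}(1), two components of the two kinds meet in dimension at least $34$ at $x_0$. As $34>26$, they have a common irreducible closed point. This contradicts the first paragraph.
\end{proof}

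\subsection{Ordinary vectors and the Sen operator}\label{s:nonexact}

Suppose now that each $\gr_ir_x$ is a direct sum of crystalline characters. List them as $\chi_1,\dots,\chi_{26}$, in any order compatible with the blocks. Let $\delta$ and $\nu=\delta|_{T_0}$ be given by \eqref{eq:norm}, and put $z=(x,\delta)$ and $h_j=h_j(\nu)$.

Let $H_z$ be the generalized $z$-eigenspace of $\mathbb T[T]$ in the part of $\Hom_{\mathrm{cts}}(M^B,E)$ on which $T_0$ acts by $\nu$. It is a finite-dimensional representation of $G_K$. We call an endomorphism \emph{exact} if its kernel equals its image.

\begin{prop}\label{prop:nonexact}
Suppose that $\chi_{13}=\chi_{14}$, and that $h=h_{13}$ is different from $h_j$ for $j\ne13,14$. Let $\Theta$ be the Sen operator of $H_z|_D$. Then $\Theta+h$ is not exact on its generalized kernel. In particular $H_z\neq0$.
\end{prop}

\begin{proof}
\emph{Step 1: nearby points.} The maximal pro-$p$ quotient of $D$ is free on an inertial element $g_0$ and a Frobenius element $\varphi_0$. Since $\gr_i\bar r$ is scalar, a lift of it amounts to a pair of matrices, the images of $g_0$ and $\varphi_0$.

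By Proposition~\ref{prop:smooth}, the $E$-points of $\Spec R_\infty$ near $x$ form a $p$-adic manifold contained in $\Supp M_\infty$. It carries an analytic family of irreducible representations $r_y$. The same proposition shows that the map sending $y$, with bases of the $\gr_ir_y$, to the resulting pairs of matrices is a submersion at $x$. So it is open near $x$. We start from bases in which the $\gr_ir_x$ are diagonal in the chosen order.

Call $y$ \emph{generic} if the eigenvalues of $r_y(\varphi_0)$ are multiplicatively independent. Then $r_y$ has Zariski dense image in $\GL_{26}$, by Lemma~\ref{lem:image}(2). By Lemma~\ref{lem:CH} and Proposition~\ref{prop:lgc}(3), the fibre of $M_\infty^B$ at any point $(y,\delta')$ is dual to a sum of copies of $r_y$.

\emph{Step 2: the support of $M_\infty^B$.} If the pairs of matrices at $y$ are upper triangular, their diagonals define a character $\delta_y$ near $\delta$. We claim that $(y,\delta_y)\in\Supp M^B_\infty$. This set is closed and the map of Step 1 is open. So we may assume that $y$ is generic and that none of the nine pairs commutes.

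By (P2), $(y,\delta')$ is in the support for some reordering $\delta'$ of $\delta_y$ within the blocks. By Step 1, the relation \eqref{eq:ordrel} for $\delta'$ holds on $\gr_ir_y$. This is a nonsplit extension of distinct characters, so $\delta'=\delta_y$. The claim follows. It includes the case $(y,\delta_y)=z$.

\emph{Step 3: an inertia operator.} Let $\mathcal W$ be the quotient of $\gr_0M^B_\infty$ by $\chi_{13}(g_0)-\chi_{14}(g_0)\in\Lambda_\infty$. It is finite and free over the corresponding quotient $\Lambda'$ of $\Lambda_\infty$. By \eqref{eq:ordrel}, the operator $\mathsf N=g_0-\chi_{13}(g_0)$ satisfies, on the dual of $\mathcal W$,
\begin{equation}\label{eq:N}
\mathsf N^2=0,\qquad\varphi_0\mathsf N=\chi_{13}(\varphi_0)\mathsf N,\qquad\mathsf N\varphi_0=\chi_{14}(\varphi_0)\mathsf N.
\end{equation}
For a point $z'$ of $\Supp\mathcal W$, let $\mathcal W(z')$ be the localization at $z'$ of the fibre of $\mathcal W$ over $\Lambda'$. Thus $\mathcal W(z)$ is dual to $\gr_0H_z$. We claim that $\mathsf N$ is not exact on $\mathcal W(z)$.

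Suppose that it is. By the local criterion for flatness, $\mathsf N$ is exact on $\mathcal W$ at $z$, and its cokernel is $\Lambda'$-flat there. Both conditions are open. So $\mathsf N$ is exact on $\mathcal W(z')$ for all $z'$ near $z$.

By Steps 1 and 2 we can take $z'=(y,\delta_y)$, where $y$ is generic, all its pairs are diagonal, and $g_0$ is scalar on $\gr_0r_y$. Let $\m'$ be the maximal ideal of $z'$. By Step 1, $\mathcal W(z')/\m'$ is dual to a nonzero sum of copies of $\gr_0r_y$. So $\mathsf N\mathcal W(z')\subset\m'\mathcal W(z')$, and both generalized eigenspaces of $\varphi_0$ in $\mathcal W(z')$ are nonzero. By \eqref{eq:N}, one of them, say $V$, is killed by $\mathsf N$ and contains its image. Then
\[
\operatorname{im}\mathsf N\subset\m'V\subsetneq V\subset\ker\mathsf N,
\]
a contradiction.

\emph{Step 4: the Sen operator.} The graded pieces of $H_z$ other than $\gr_0$ do not have the weight $h$. So the generalized kernel of $\Theta+h$ is identified with $\gr_0H_z\otimes\C_p$. Let $A$ be the image of $E[T]$ in $\End(\gr_0H_z)$. Inertia is normally generated by $g_0$ in the pro-$p$ quotient of $D$. So by \eqref{eq:N} it acts on $\gr_0H_z\otimes\eps^h$ through $1+A\mathsf N$.

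By Sen's theorem \cite{Sen}, $\Theta+h\in(A\otimes\C_p)\mathsf N$. By Step 3 the rank of $\mathsf N$ is less than half the dimension of $\gr_0H_z$. The same is therefore true of $\Theta+h$.
\end{proof}

\section{Classicality}\label{s:class}

In this section we prove Theorem~\ref{thmC}. We keep the hypotheses of Proposition~\ref{prop:nonexact}, and assume moreover that
\begin{equation}\label{eq:gap}
h_{j+1}-h_j\ge15\qquad(j\ne13).
\end{equation}
We will show that if $z$ were not classical, then $\Theta+h$ would be exact.

\subsection{A review of geometric Sen theory}\label{s:sen}

Ball quotients have canonical toroidal compactifications. So all Hecke operators and $\GL_{26}(\Q_p)$ act on the compactified Shimura variety $\mathcal S$ of infinite level at $p$ over $\C_p$. Let $\g=\mathfrak{gl}_{26}$, with standard representation $\St$. The Hodge--Tate period map sends $\mathcal S$ to a flag variety $\Fl\simeq\mathbb P^{25}$. Let $\mathfrak u^0$ be the bundle of nilpotent radicals on $\Fl$, and $\mathfrak l=\mathfrak{gl}_1\times\mathfrak{gl}_{25}$ the Levi factor. Let $\OO^\la$ be the sheaf of locally analytic sections of the completed structure sheaf $\widehat\OO$ of $\mathcal S$.

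The following results are due to Rodr\'iguez Camargo \cite[\S\S4--7]{RC}; see also \cite[\S4]{BCGP}.
\begin{itemize}
\item[(S1)] The sheaf $\OO^\la$ computes the derived locally analytic vectors of $\widehat\OO$. Its cohomology is the locally analytic completed cohomology with coefficients in $\C_p$.
\item[(S2)] The bundle $\mathfrak u^0$ kills $\OO^\la$. So the centre $Z(\mathfrak l)$ of the enveloping algebra acts on $\OO^\la$, equivariantly and $\OO_{\Fl}$-linearly, and $Z(\g)$ acts through the Harish-Chandra map $Z(\g)\to Z(\mathfrak l)$. The Sen operator on completed cohomology is $-\vartheta$, where $\vartheta\in Z(\mathfrak l)$ is the Hodge cocharacter.
\item[(S3)] For an irreducible equivariant bundle $\mathcal E$ on $\Fl$, the sheaf $(\mathcal E\otimes\OO^\la)^\g$ consists of the finite level sections of the canonical extension of the corresponding automorphic bundle. Moreover $H^i(\g,\mathcal E\otimes\OO^\la)=(\mathcal E\otimes\wedge^i\mathfrak u^{0,\vee}\otimes\OO^\la)^\g$.
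\end{itemize}

With the choice made in (R4), $\Fl$ is the space of lines in $\St^\vee$, and $\vartheta$ is $1$ on the line and $0$ on the quotient. This is read off from the Hodge--Tate weights in regular weight. We write $Z(\mathfrak l)$ as the ring of polynomials in $\vartheta,\eta_1,\dots,\eta_{25}$ which are symmetric in the $\eta_k$. The coordinates are normalized so that $Z(\g)$ consists of the polynomials symmetric in all $26$ variables, and acts on the Verma module $\Ver(\mu)$ by evaluation at $(h_1(\mu),\dots,h_{26}(\mu))$.

On $\mathcal E\otimes\OO^\la$ we let $\g$ act diagonally and $Z(\mathfrak l)$ act on the second factor. On $\OO(1)\otimes\OO^\la$, the centre $Z(\g)$ then acts by evaluation at
\begin{equation}\label{eq:shift}
(\vartheta-1,\eta_1,\dots,\eta_{25}).
\end{equation}

For an object $Y$ of category $\mathcal O$ with weights in $\Z^{26}$, on which $B$ acts algebraically, put
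\[
\mathcal C(Y,\mathcal E)=R\Hom_\g\bigl(Y,R\Gamma(\mathcal S,\mathcal E\otimes\OO^\la)\bigr)^{B_0}.
\]
As in \cite[\S4]{BCGP}, $B$ acts smoothly on the $R\Hom$. So $\mathcal C(Y,\mathcal E)$ is a bounded complex, exact in $Y$ and in $\mathcal E$. It has commuting actions of $\mathbb T$, of $Z(\mathfrak l)$, and of the operators $\sum_{n\in N_0/uN_0u^{-1}}nu$ for $u$ in the monoid $T^+$ of elements of $T$ which contract $N_0$.

Let $U$ be the operator for $t_p=\mathrm{diag}(p^{25},\dots,p,1)$. Put $\delta^{\mathrm{sm}}=\delta\nu^{-1}$, an unramified character, and $\alpha=\delta^{\mathrm{sm}}(t_p)$.

\begin{defi}
Take the $i$th cohomology of the fibre of $\mathcal C(Y,\mathcal E)\to\mathcal C(Y,\mathcal E)[(U-\alpha)^{-1}]$, and localize it at the point $(x,\delta^{\mathrm{sm}},\vartheta=h)$ of $\mathbb T\otimes\C_p[T^+][\vartheta]$. We denote the result by $F^i(Y,\mathcal E)$.
\end{defi}

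These groups vanish for large $|i|$, and form long exact sequences in each variable.

\subsection{Verma modules}

\begin{lemma}\label{lem:verma}
\begin{enumerate}
\item The group $F^i(\Ver(\nu),\OO)$ is zero for $i\ne25$. For $i=25$ it is the generalized kernel of $\Theta+h$ on $H_z\otimes\C_p$, and $\vartheta=-\Theta$ on it.
\item If $v_p(\mu(t_p))<v_p(\nu(t_p))$, then $F^*(Y,\OO(1))=0$ for $Y=\Ver(\mu)$ and for its simple quotient.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the Iwahori subgroup containing $B_0$. Let $\mathbb A_\mu$ be the space of locally analytic functions on $I$ on which $B_0$ acts on the right by $\mu$. We have $R\Hom_\g(\Ver(\mu),\mathcal C^\la(I,E))^{B_0}=\mathbb A_\mu$. So by (S1), $\mathcal C(\Ver(\mu),\mathcal E)$ is the pro-Kummer-\'etale cohomology of the compactified Shimura variety of level $I$, with coefficients in $\mathbb A_\mu\widehat\otimes(\mathcal E\otimes\widehat\OO)$. The space $\mathbb A_\mu$ is a union of Banach spaces $\mathbb A_{\mu,k}$ of functions with a fixed radius of analyticity. We have $U=\mu(t_p)^{-1}U^\circ$, where $U^\circ$ is the Hecke correspondence acting on $\mathbb A_\mu$ by a contraction of $I/B_0$. This contraction preserves the unit balls $\mathbb A_{\mu,k}^+$.

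(1) For $\mathcal E=\OO$ we obtain overconvergent cohomology, which has slope decompositions. So we are taking the generalized $z$-eigenspace in its slope zero part, and only the summand at $\m$ contributes. As the dual of $\widetilde H$ is projective, this summand lies in degree $25$. It consists of the $N_0$-invariant locally analytic vectors of weight $\nu$ in completed cohomology. The slope zero vectors among them are the ordinary ones \cite{Eme}. This gives $H_z\otimes\C_p$, and (S2) gives the rest.

(2) The bundle $\OO(1)$ is a quotient of $\St\otimes\OO$. The image $\mathcal L^+$ of $\Z_p^{26}\otimes\widehat\OO^+$ is preserved by all integral matrices. So $U^\circ$ acts on the cohomology complex of $\mathbb A^+_{\mu,k}\widehat\otimes\mathcal L^+$, which is derived $p$-complete. Now
\[
\alpha-U=\alpha\bigl(1-\alpha^{-1}\mu(t_p)^{-1}U^\circ\bigr),
\]
and $\alpha^{-1}\mu(t_p)^{-1}$ has positive valuation because $\delta$ is unitary. So the second factor is invertible on that complex. Inverting $p$ and letting $k$ grow proves the claim for $\Ver(\mu)$. Smaller weights satisfy the same inequality, so the claim for simple modules follows by induction.
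\end{proof}

\subsection{Translation from the wall}

Let $\mathbf e_j$ be the standard basis of $\St$, which we also use for its weights. Put $\nu'=\nu+\mathbf e_{13}$ and $\nu''=\nu+\mathbf e_{14}$. The numbers $h_j(\nu')$ are
\[
h_1<\dots<h_{12}<h-1<h<h_{15}<\dots<h_{26}.
\]
So $\nu'$ is dominant, $\nu''=s_{13}\cdot\nu'$ for the dot action, and $\Ver(\nu'')$ embeds in $\Ver(\nu')$.

The module $\St\otimes\Ver(\nu)$ has a filtration with graded pieces $\Ver(\nu+\mathbf e_j)$. On the $j$th piece the Casimir element $\Omega=\sum E_{ij}E_{ji}$ acts by $\Omega(\nu)+26-2h_j$. Let $\Xi$ be the generalized eigenspace for $\Omega(\nu)+26-2h$. It is a direct summand, and there is an exact sequence
\begin{equation}\label{eq:Xi}
0\to\Ver(\nu')\to\Xi\to\Ver(\nu'')\to0.
\end{equation}
Let $\partial$ be the composite $\Xi\to\Ver(\nu'')\to\Ver(\nu')\to\Xi$.

\begin{lemma}\label{lem:transl}
There is an isomorphism $F^*(\Ver(\nu),\OO)\simeq F^*(\Xi,\OO(1))$, under which $\vartheta-h$ is a nonzero multiple of the map induced by $\partial$.
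\end{lemma}

\begin{proof}
Consider the Euler sequence $0\to\OO\to\St^\vee\otimes\OO(1)\to\mathcal T\to0$. The tangent bundle $\mathcal T$ is irreducible, and the Hodge cocharacter acts on it by $-1$. So, as in \eqref{eq:shift}, $\prod_j(\vartheta-1-h_j)$ vanishes on the cohomology of $\mathcal C(\Ver(\nu),\mathcal T)$. Since $h-1$ is not among the $h_j$, we get $F^*(\Ver(\nu),\mathcal T)=0$. Hence
\[
F^*(\Ver(\nu),\OO)\simeq F^*(\St\otimes\Ver(\nu),\OO(1)).
\]
For $j\neq13,14$, the number $h-1$ is not among the $h_k(\nu+\mathbf e_j)$. So only $\Xi$ contributes, by \eqref{eq:shift}.

By \eqref{eq:shift} again, $\Omega$ acts on $\OO(1)\otimes\OO^\la$ as $\Omega|_{\OO^\la}+26-2\vartheta$. On the left side of the isomorphism $\Omega|_{\OO^\la}$ is the scalar $\Omega(\nu)$. So $-2(\vartheta-h)$ is induced by the nilpotent part of $\Omega$ on $\Xi$.

It remains to compute this nilpotent part. Let $v$ generate $\Ver(\nu)$. On $\St\otimes\Ver(\nu)$, the element $\Omega$ differs by a scalar from $2\sum E_{ij}\otimes E_{ji}$. Modulo the submodule generated by the $\mathbf e_i\otimes v$ with $i\le12$, we have
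\[
\Bigl(\sum_{i,j}E_{ij}\otimes E_{ji}\Bigr)(\mathbf e_{14}\otimes v)=\sum_{i\le14}\mathbf e_i\otimes E_{14,i}v\equiv(\nu_{14}-13)\,\mathbf e_{14}\otimes v+E_{14,13}(\mathbf e_{13}\otimes v).
\]
The last term generates $\Ver(\nu'')\subset\Ver(\nu')$. So the nilpotent part is a nonzero multiple of $\partial$.
\end{proof}

\subsection{The classicality theorem}

\begin{thm}\label{thm:classical}
Under the hypotheses of this section, there is a nonzero automorphic form on $G$ of the fixed tame level which is invariant under $B_0$, is an eigenvector for $\mathbb T[T^+]$ with eigenvalues $\iota(x,\delta^{\mathrm{sm}})$, and has the generalized infinitesimal character corresponding to the Hodge--Tate weights $h_1,\dots,h_{26}$.
\end{thm}

\begin{proof}
Write $F^i(Y)$ for $F^i(Y,\OO(1))$. Let $V_{\nu'}$ be the finite-dimensional quotient of $\Ver(\nu')$. We claim that $F^*(V_{\nu'})\neq0$. Suppose otherwise.

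The other constituents of $\Ver(\nu')/\Ver(\nu'')$ have highest weights $\mu=w\cdot\nu'$ with $w\ne1,s_{13}$. So $\mu\le s_j\cdot\nu'$ for some $j\ne13$. By \eqref{eq:gap},
\[
v_p(\mu(t_p))\le v_p(\nu'(t_p))-14=v_p(\nu(t_p))-1.
\]
By Lemma~\ref{lem:verma}(2), the map $F^*(\Ver(\nu'))\to F^*(\Ver(\nu''))$ is then an isomorphism. Call this common space $A^*$. The sequence \eqref{eq:Xi} gives
\[
\cdots\to A^i\to F^i(\Xi)\to A^i\to A^{i+1}\to F^{i+1}(\Xi)\to\cdots,
\]
and the composite $F^i(\Xi)\to A^i\to F^i(\Xi)$ is induced by $\partial$.

By Lemmas~\ref{lem:verma}(1) and \ref{lem:transl}, $F^i(\Xi)=0$ for $i\neq25$. So $A^i\to A^{i+1}$ is injective for $i>25$ and surjective for $i<24$. As $A^*$ is bounded, it lies in degree $25$, and
\[
0\to A^{25}\to F^{25}(\Xi)\to A^{25}\to0
\]
is exact. Thus $\Theta+h$ is exact on its generalized kernel. This contradicts Proposition~\ref{prop:nonexact} and proves the claim.

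By (S3), $\mathcal C(V_{\nu'},\OO(1))$ has a finite filtration whose graded pieces are shifts of the $B_0$-invariants in the coherent cohomology of irreducible automorphic bundles. On the piece for a bundle $\mathcal E$, the ring $Z(\mathfrak l)$ acts by the infinitesimal character of $\mathcal E^\vee$. By \eqref{eq:shift}, the only character of $Z(\mathfrak l)$ which occurs in $F^*(V_{\nu'})$ is
\[
\vartheta=h,\qquad\{\eta_k\}=\{h_j:j\ne13\}.
\]
So $(x,\delta^{\mathrm{sm}})$ occurs in the coherent cohomology of the bundle with this character. By Su's theorem \cite{Su}, that cohomology is a relative Lie algebra cohomology of the space of automorphic forms on $G$, compatibly with the action of the finite adelic points. By the Casselman--Osborne lemma, only forms with the stated infinitesimal character contribute.
\end{proof}

\section{Cuspidal representations of $\GL_{26}$}\label{s:final}

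In this section we prove Theorem~\ref{thmA}. Fix an admissible quadruple $(a,b,c,d)$.

\subsection{Galois representations of given weight}

\begin{prop}\label{prop:rho}
The component $Z$ of \S\ref{s:F4} has a $\overline\Q_p$-point $\rho$ of weight $(a,b,c,d)$. Every such $\rho$ is crystalline at $p$ and has Zariski dense image in $\Ff$. For every $K\in\mathcal K$, the point $r(\rho)$ satisfies the hypotheses of Theorem~\ref{thm:classical}.
\end{prop}

\begin{proof}
Write $Z=\Spec A$ with $A$ a domain. Its generic fibre is an irreducible closed subset of $X$ containing $x_0$. By Theorem~\ref{thm:proaut} it lies in $X^{\mathrm{aut}}$, for every $K\in\mathcal K$.

By (P2), each of its closed points lifts to $\Supp M^B$, for one of the $2^9$ orderings of the weights of $\rr$ compatible with height. As $Z$ is irreducible, one ordering works for all points. Since $M^B$ is finite over $\Lambda$, the closed subring of $A$ generated by traces is contained in a finite $\Lambda_{\Ff}$-algebra. The ring $A$ is a quotient of $R$, so it is finite over that subring, and hence over $\Lambda_{\Ff}$. As $\dim A\ge5=\dim\Lambda_{\Ff}$, the map $Z\to\Spec\Lambda_{\Ff}$ is surjective. This gives $\rho$.

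In \eqref{eq:weights}, two numbers of the same height differ by $a-b$, $a-c$, $a-d$ or $d-b$, and these are nonzero multiples of $70$. From one height to the next, the increase is one of
\[
a,\quad b,\quad c,\quad d,\quad b+c-a,\quad c+d-a,\quad a+b-d.
\]
Each of these is at least $70$ by Definition~\ref{def:adm}. So ordering the characters of $r(\rho)|_D$ by increasing weight is compatible with the blocks, and \eqref{eq:gap} holds. The condition on the middle block is \eqref{eq:zero}. Also $\rr\circ\rho|_D$ is ordinary and its distinct weights differ by more than $1$, so it is crystalline.

Let $H$ be the identity component of the Zariski closure of the image of $\rho$. By Lemma~\ref{lem:image} and the proof of Proposition~\ref{prop:X}(2), $\rr|_H$ is either irreducible or a sum of irreducible representations of dimensions $17$ and $9$. In particular $H$ is reductive. By Dynkin's classification, recalled in \cite[\S4.3]{Shan}, the maximal proper connected reductive subgroups of $\Ff$ decompose $\rr$ as
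\[
1+9+16,\qquad12+14,\qquad8+9+9,\qquad5+21,\qquad9+17,
\]
the last being the principal $\mathrm{PGL}_2$. So if $H\neq\Ff$, it is this $\mathrm{PGL}_2$. Then a nonzero Hodge--Tate weight of $\rr\circ\rho$ would be repeated, which is not the case. Hence $H=\Ff$, and $r(\rho)$ is irreducible.
\end{proof}

\subsection{Automorphy over $K$}

We fix such a $\rho$.

\begin{lemma}\label{lem:small}
Let $r'$ be a semisimple $p$-adic representation of $G_K$ of dimension less than $26$. Suppose that for almost all $w$ it is unramified and the eigenvalues of $r'(\Frob_w)$ are among those of $\rr\rho(\Frob_w)$. Then $r'$ is trivial.
\end{lemma}

\begin{proof}
The condition on eigenvalues extends to the Zariski closure $H$ of the image of $(\rho,r')$, which is reductive. The kernel of $H\to\Ff$ is then unipotent, hence trivial. So $r'$ comes from a representation of $\Ff$ of dimension less than $26$.
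\end{proof}

\begin{prop}\label{prop:K}
For every $K\in\mathcal K$ there is a cuspidal representation $\Pi_K$ of $\GL_{26}$ over $K$, with weights $\HT(a,b,c,d)$, which is unramified at all places split over $\Q$. Its Satake parameter at $w$ is $\iota\,\rr\rho(\Frob_w)^{\mathrm{ss}}$ for almost all $w$, including all split $w\nmid p$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:classical} to $r(\rho)$. The Hecke eigenvalues cannot come from a proper parabolic subgroup. Otherwise the factor $\mathrm U(24)$ would give, by (R1) and (R2), a representation $r'$ as in Lemma~\ref{lem:small} with $24$ distinct Hodge--Tate weights. So they come from a cuspidal representation $\pi_G$ of $G$.

The eigenvalue $\delta^{\mathrm{sm}}$ of $T^+$ shows that $\pi_{G,p}$ is a subquotient of an unramified principal series. By \eqref{eq:norm}, its parameters multiplied by $p^{25/2}$ are the crystalline Frobenius eigenvalues of the $\chi_j$, which have valuations $h_j$. No two of them have ratio $p$. So this principal series is irreducible, and $\pi_{G,p}$ is unramified.

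Let $\Pi$ be the base change of $\pi_G$ given by (R1), and suppose that it is not cuspidal. Its cuspidal constituents partition the weights $h_1,\dots,h_{26}$. At most one of them contains both $h_{13}$ and $h_{14}$, and the others are regular. By (R2) and Lemma~\ref{lem:small}, a regular constituent is a character of weight $h$. There is at least one such constituent, so none contains both $h_{13}$ and $h_{14}$. Then all constituents are regular and all weights equal $h$, which is absurd.

So $\Pi$ is cuspidal, and by (R1) it agrees with $\pi_G$ at all split places. Let $\Pi_K$ be its twist by $|\cdot|^{-25/2}$ and by the inverse of the Hecke character of $\psi$.
\end{proof}

\subsection{Descent to $\Q$}\label{s:descent}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We use quadratic base change and descent \cite[Chapter 3]{AC}. By strong multiplicity one, $\Pi_K$ is invariant under $\mathrm{Gal}(K/\Q)$. So it is the base change of a cuspidal representation $\pi^K$, unique up to twist by the quadratic character $\chi_K$.

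Every coset of an open subgroup of $G_\Q$ has Zariski dense image in $\Ff$, so $\tr\rr\rho$ does not vanish on it. It follows that the base changes of $\pi^K$ to multiquadratic fields are cuspidal, and that $\pi^K$ has no nontrivial self-twist.

For $K\neq K'$, the representations $\pi^K$ and $\pi^{K'}$ have the same base change to $KK'$. So they differ by a twist in $\langle\chi_K,\chi_{K'}\rangle$. Fix two fields $K_1\ne K_2$ in $\mathcal K$, and choose the descents so that $\pi^{K_1}=\pi^{K_2}=\pi$. For any other $K$, we have $\pi^K=\pi\otimes\chi$ for a unique character $\chi$, and
\[
\chi\in\langle\chi_{K_1},\chi_K\rangle\cap\langle\chi_{K_2},\chi_K\rangle=\langle\chi_K\rangle.
\]
Thus the base change of $\pi$ is $\Pi_K$ for every $K\in\mathcal K$.

Every prime $\ell$ splits in some $K\in\mathcal K$, by \S\ref{s:residual}. By Proposition~\ref{prop:K}, $\pi_\ell$ is therefore unramified, and for $\ell\ne p$ its Satake parameter is $\iota\,\rr\rho(\Frob_\ell)^{\mathrm{ss}}$. In particular $\pi$ is self-dual. Its weights are those of $\Pi_K$, namely $\HT(a,b,c,d)$. The properties of $\rho$ are given by Proposition~\ref{prop:rho}.
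\end{proof}

\end{document}
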